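\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm, amssymb, amsmath, amsfonts}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\La}{\Lambda}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\title[Length scales in supercritical percolation]{Polynomial equivalence of length scales in supercritical percolation}
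\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the length scales of supercritical Bernoulli bond percolation in dimension $3$ and higher. The correlation length of the finite clusters, the inverse surface tension, and the thickness of slab required for percolation are shown to be bounded by fixed powers of one another, uniformly down to the critical point. We also bound the effective conductivity from below by a negative power of the correlation length. The proof uses no sprinkling, so all quantities are compared at the same value of the parameter.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

\subsection{Main result}

Consider Bernoulli bond percolation with parameter $p>p_c$ on $\Z^d$, $d\ge 3$. Let $\cC$ be the cluster of the origin, and let $\La_n=\{-n,\dots,n\}^d$. The distance beyond which the model looks supercritical can be measured in several ways. The \emph{correlation length} $\xi$ describes the finite clusters:
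\[
\P\{0\lr\partial\La_n,\ |\cC|<\infty\}=e^{-n/\xi+o(n)} .
\]
The \emph{surface tension} $\tau$ is the cost per unit area of disconnecting a large box from infinity. The \emph{slab length} $L$ is the thickness from which a two-dimensional slab contains an infinite cluster with substantial probability. Renormalization arguments rest on this last kind of information, and so does what is known about transport, in particular the positivity of the \emph{effective conductivity} $\sigma$.

We prove that each of these lengths determines the others up to a power. There is $C=C(d)$ such that for every $p\in(p_c,1)$,
\begin{equation}
\label{e:intro1}
(2+\xi)^{1/C}\le 2+L\le(2+\xi)^{C},\qquad (2+\xi)^{1/C}\le 2+\tau^{-1}\le(2+\xi)^{C},
\end{equation}
and
\begin{equation}
\label{e:intro2}
\sigma\ge(2+\xi)^{-C}.
\end{equation}
In particular, if one of $\xi$, $L$, $\tau^{-1}$ has a finite critical exponent as $p\downarrow p_c$, then so do the other two, and so does the conductivity.

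\subsection{Context}

Scaling theory predicts that a near-critical system has a single diverging length, and that the other quantities are powers of it. In the plane this is well understood, thanks to duality and to Kesten's scaling relations \cite{kesten}. Chayes and Chayes \cite{cc} used planar crossing estimates to bound the conductivity in terms of the correlation length. Below $p_c$, Hammersley's inequality \cite{hammersley} is a finite-size criterion in every dimension, and it shows that the correlation length and the mean cluster size are bounded by powers of each other.

The supercritical phase in dimension $d\ge3$ has no such simple criterion. Percolation in slabs implies that finite clusters are small, by the work of Chayes, Chayes and Newman \cite{ccn} and of Kesten and Zhang \cite{kz}; see also \cite{ccgks}. Grimmett and Marstrand \cite{gm} proved that thick slabs do percolate for every $p>p_c$. Thus $\xi$, $L$ and $\tau^{-1}$ are all finite. The difficulty in comparing them lies in the direction that goes from small finite clusters to slabs. Knowing that every large cluster is infinite says nothing, a priori, about how far one must travel to join two of them.

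The known arguments for this step increase the parameter from $p$ to $p+\eps$, and they suffer exponential losses.
\begin{enumerate}
\item The construction in \cite{gm} waits for a fully open box, which takes a number of attempts exponential in the volume of that box.
\item The quantitative version of Duminil-Copin, Kozma and Tassion \cite{dkt} avoids open boxes. It requires a two-arm probability that is exponentially small in $1/\eps$, and the available two-arm estimates provide this only at exponentially large scales. The outcome is the bound $\xi\le\exp(C(p-p_c)^{-2})$.
\item Diskin, Easo, Ramanan Radhakrishnan, Sudakov and Tassion \cite{derst} recently proved supercritical sharpness on all transitive graphs, and recovered the slab theorem from it. Their exploration also uses fully open balls, and their constant is exponentially small in the volume of these balls.
\end{enumerate}
To our knowledge, no polynomial bound on $L$, $\tau^{-1}$ or $\sigma^{-1}$ in terms of $\xi$ was known for general $d\ge3$, even allowing for a change of the parameter.

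\subsection{The martingale approach}

Call an edge a contact if it separates two clusters that both reach the boundary of a large box. Aizenman, Kesten and Newman \cite{akn} showed that contacts can be counted by a martingale; see also \cite{ggr}. Roughly speaking, a cluster of volume $v$ accounts for at most $v^{1/2}$ of them. It follows that a given edge is a contact in a box of size $n$ with probability at most about $n^{-1/2}$. Cerf \cite{cerf} improved the exponent $1/2$ slightly, and showed how to replace the edge by a box of size $k$ at a cost polynomial in $k$. For renormalization one needs an exponent larger than $1$, in order to rule out contacts all along a segment of length $n$.

We use these two tools, and add an isoperimetric step. Suppose that every box of size $k$ meets a cluster reaching the boundary, and assign each vertex to the nearest such cluster. Apart from the largest one, a cluster of volume $v$ then owns a cell with surface at least of order $v^{(d-1)/d}$. By Cerf's argument, this surface produces contacts, up to a loss polynomial in $k$. Since
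\[
\frac{d-1}{d}>\frac12\qquad\text{for }d\ge3,
\]
this is more than the martingale allows. Hence the largest cell dominates the count, and the exponent improves from $1/2$ to about $d/2$. This is larger than $1$, and renormalization can start at a scale polynomial in $k$.

\subsection{Other relevant work}

Cerf's bootstrap was extended by Contreras, Martineau and Tassion \cite{cmt}, who combine it with sprinkling to prove local uniqueness on graphs of polynomial growth. Block events made of an existence condition and a two-arm condition appear there, and in the work of van den Berg and van Engelenburg \cite{bve}. The absence of percolation at $p_c$ was proved in the recent preprints \cite{oai}, and the truncated one-arm probability in high dimensions is studied in \cite{highd}. We do not use these results.

Local uniqueness, in the form introduced by Pisztora \cite{pisztora}, is the starting point of quantitative homogenization on the infinite cluster \cite{ad}. Theorem~\ref{t:cond} below shows that it sets in at a scale polynomial in $\xi$. For elliptic equations with high contrast, a polynomial bound on the scale at which homogenization sets in was obtained by Armstrong, Kuusi and Loher \cite{akl}, by unrelated methods.

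\subsection{Organization and notation}

Section~\ref{s:main} contains the definitions and the precise statements. Two known connection estimates are recalled in Section~\ref{s:conn}, and the two bounds on contacts in Section~\ref{s:bdry}. The isoperimetric argument is in Section~\ref{s:int}. We renormalize in Section~\ref{s:ren}, and compare the lengths in Section~\ref{s:len}.

All constants $c,C$ depend only on $d$, and $a\les b$ means $a\le Cb$. Distances are measured in the supremum norm $|\cdot|$. We set $\La_n(x)=x+\La_n$ and $\partial\La_n(x)=\{y:|y-x|=n\}$. For an edge $e$ and a set of vertices $B$, the notation $e\subset B$ means that both endpoints of $e$ are in $B$. Connections ``in $B$'' and clusters ``of $B$'' use only such edges. Harris' inequality states that increasing events are positively correlated, and so are decreasing events; see \cite{grimmett}.

\section{Definitions and main results}
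\label{s:main}

Throughout, $d\ge3$. Under $\P=\P_p$, the variables $\omega_e\in\{0,1\}$ are independent, and the edge $e$ is open ($\omega_e=1$) with probability $p$. With $S_n=\Z^2\times\{-n,\dots,n\}^{d-2}$, we define
\begin{align*}
\xi(p)^{-1}&:=\liminf_{n\to\infty}\ -\frac1n\log\P\{0\lr\partial\La_n,\ |\cC|<\infty\},\\
\tau(p)&:=\liminf_{n\to\infty}\ -\frac1{n^{d-1}}\log\P\{\La_n\nlr\infty\},\\
L(p)&:=\inf\big\{n\ge1:\ \P\{0\lr\infty\text{ in }S_n\}\ge1/n\big\},\\
\chi_r(p)&:=\E\big\{|\cC|^r\,1_{\{|\cC|<\infty\}}\big\}.
\end{align*}

\begin{thm}
\label{t:main}
There exist $r$ and $C$, depending only on $d$, such that the following holds for every $p\in(p_c,1)$. If $X$ and $Y$ are any two of the quantities $\xi(p)$, $L(p)$, $\tau(p)^{-1}$ and $\chi_r(p)$, then
\[
2+X\le(2+Y)^C .
\]
\end{thm}

\begin{rem}
The least $n$ for which $S_n$ percolates is at most $L(p)$, so it is also bounded by $(2+\xi)^C$.
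\end{rem}

Let $(T_x\omega)_e=\omega_{x+e}$. The effective conductivity is given by the usual variational formula (see \cite{biskup}),
\begin{equation}
\label{e:sigma}
\sigma(p):=\inf_\varphi\cE(\varphi),\qquad
\cE(\varphi):=\sum_{i=1}^d\E\Big\{\omega_{\{0,e_i\}}\big(1_{\{i=1\}}+\varphi(T_{e_i}\omega)-\varphi(\omega)\big)^2\Big\},
\end{equation}
where $\varphi$ ranges over functions of finitely many edges. We write $U_m$ for the local uniqueness event that exactly one cluster of $\La_{2m}$ meets both $\La_m$ and $\partial\La_{2m}$.

\begin{thm}
\label{t:cond}
There exists $C$ such that for every $p\in(p_c,1)$ and $m\ge1$,
\[
\sigma(p)\ge(2+\xi(p))^{-C}\qquad\text{and}\qquad
\P\{U_m^c\}\le Cm^{2d}\exp\Big(-\frac{m}{(2+\xi(p))^{C}}\Big).
\]
\end{thm}

Both theorems follow from a finite-size criterion that asks only for a polynomial estimate at one scale. Set
\[
a:=2d^2+d,\qquad A:=48\,a\,d,
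\]
and consider, for an integer $k$, the condition
\begin{equation}
\label{e:H}
\P\{\La_k\nlr\partial\La_{k^A}\}\le k^{-A}.
\end{equation}

\begin{thm}
\label{t:crit}
There exist $k_0$ and $C$ such that if $p\in[p_c,1)$ and \eqref{e:H} holds for some $k\ge k_0$, then
\[
L(p)\le k^C,\qquad \tau(p)\ge k^{-C},\qquad\sigma(p)\ge k^{-C},\qquad p-p_c\ge k^{-C},
\]
and $\P\{U_m^c\}\le Cm^{2d}\exp(-m/k^C)$ for every $m\ge1$.
\end{thm}

The bound on $p-p_c$ has two consequences that involve no comparison.

\begin{cor}
\label{c:crit}
For every $k\ge k_0$, we have $\P_{p_c}\{\La_k\nlr\partial\La_{k^A}\}>k^{-A}$. Moreover, each quantity $X$ of Theorem~\ref{t:main} satisfies $2+X\ge(p-p_c)^{-1/C}$. In particular, $\tau(p)$ vanishes at least as fast as a power of $p-p_c$.
\end{cor}

\begin{rem}
We do not prove that $\xi(p)$ is bounded by a power of $(p-p_c)^{-1}$, nor do we bound $\sigma$ from above in terms of $\xi$. Our exponents are far from the predicted ones. The value of $r$ is large, and the argument does not cover the mean size $\chi_1$ of the finite clusters.
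\end{rem}

\section{Connections in finite boxes}
\label{s:conn}

From now on $p\in[p_c,1)$. In particular, $p$ is bounded below by a constant depending only on $d$. The two estimates of this section are known, and we include the short proofs.

\begin{lem}
\label{l:ham}
For every $m\ge1$, each face of $\La_m$ contains a vertex $y$ such that $\P\{0\lr y\text{ in }\La_m\}\ges m^{1-d}$.
\end{lem}

\begin{proof}
The criterion of \cite{hammersley}, in the form given in \cite{dct}, states that for $p\ge p_c$ and every finite set $S\ni0$,
\[
p\sum_{\substack{y\in S,\ y'\notin S\\ y\sim y'}}\P\{0\lr y\text{ in }S\}\ge1 .
\]
For $S=\La_m$ the sum has $2d(2m+1)^{d-1}$ terms, so one of them is $\ges m^{1-d}$. The faces are equivalent by symmetry.
\end{proof}

The next estimate is due to Cerf \cite{cerf}.

\begin{lem}
\label{l:two}
For every $m\ge1$ and $u,v\in\La_m$,
\[
\P\{u\lr v\text{ in }\La_{2m}\}\ges m^{-2d(d-1)}.
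\]
\end{lem}

\begin{proof}
Let $w$ and $w'=w+2\ell e_i$ belong to $\La_m$, with $\ell\ge1$. The boxes $\La_\ell(w)$ and $\La_\ell(w')$ lie in $\La_{2m}$ and share a face. By Lemma~\ref{l:ham} and a reflection, some vertex of this face is connected to each of the two centers, in the corresponding box, with probability $\ges\ell^{1-d}$. Harris' inequality gives $\P\{w\lr w'\text{ in }\La_{2m}\}\ges m^{-2(d-1)}$. Changing one coordinate at a time, we go from $u$ to $v$ with at most $d$ such moves and $d$ single edges. We conclude by Harris' inequality again.
\end{proof}

\section{Properties of boundary clusters}
\label{s:bdry}

Let $n\ge2$ be an integer, and set
\[
J:=12d+1,\qquad N:=(J+1)n,\qquad\La:=\La_N,\qquad B_j:=\La_{jn}\quad(1\le j\le J).
\]
A \emph{boundary cluster} is a cluster of $\La$ that meets $\partial\La$. We list the boundary clusters as $K_1,K_2,\dots$, and view them as sets of vertices. A \emph{contact} is an edge whose endpoints lie in two different boundary clusters; it is necessarily closed. Define
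\[
X_j:=\sum_{e\subset B_j}\P\{e\text{ is a contact}\}.
\]

We first bound $X_j$ from above, following \cite{akn,ggr}.

\begin{prop}
\label{p:mart}
For $1\le j\le J$,
\[
X_j\les\sqrt{\log n}\,\Big(1+\E\Big\{\sum_i|K_i\cap B_j|^{1/2}\Big\}\Big).
\]
\end{prop}

\begin{proof}
For a set of vertices $S$, let $E(S)$ be the set of edges $e\subset B_j$ with at least one endpoint in $S$, and let
\[
H(S):=\sum_{e\in E(S)}(p-\omega_e).
\]
Write $K=\bigcup_iK_i$. An edge of $E(K)$ belongs to two of the sets $E(K_i)$ if it is a contact, and to exactly one otherwise. Since contacts are closed,
\[
\sum_iH(K_i)=H(K)+p\,\#\{\text{contacts }e\subset B_j\}.
\]
The event that some endpoint of $e$ is connected to $\partial\La$ does not depend on $\omega_e$. Hence $\E\{H(K)\}=0$, and
\begin{equation}
\label{e:akn}
pX_j\le\E\Big\{\sum_i|H(K_i)|\Big\}.
\end{equation}

Fix $v\in B_j$, and let $\cC_v$ be its cluster in $\La$. Explore $\cC_v$ by revealing, one at a time, the edges of $\La$ adjacent to the part already found. Record the value $p-\omega_e$ whenever the revealed edge lies in $B_j$, and continue with independent copies once the exploration has ended. The recorded values are independent and centered, and each takes values in an interval of length one. If $M_t$ is the sum of the first $t$ of them, then
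\[
H(\cC_v)=M_T,\qquad\text{where }T=|E(\cC_v)|\le2d\,|\cC_v\cap B_j| .
\]
By Hoeffding's inequality, $\P\{|M_t|>(2dt\log n)^{1/2}\}\le2n^{-4d}$. We take a union bound over $v\in B_j$ and $t\le d|\La|$. Outside an event of probability $\les n^{-2d}$, every boundary cluster then satisfies
\[
|H(K_i)|\les\big(|K_i\cap B_j|\log n\big)^{1/2}.
\]
(If $K_i$ does not meet $B_j$, then $H(K_i)=0$.) On the exceptional event, $\sum_i|H(K_i)|\les n^d$. Inserting these bounds in \eqref{e:akn} gives the result.
\end{proof}

Let $D_\ell(x)$ be the event that at least two boundary clusters meet $\La_\ell(x)$. The following argument from \cite{cerf} turns such an encounter into a contact.

\begin{prop}
\label{p:glue}
Let $\ell\ge1$ and $1\le j\le J$, and let $B$ be a set of vertices such that $\La_{2\ell}(x)\subset B_j$ for every $x\in B$. Then
\[
\sum_{x\in B}\P\{D_\ell(x)\}\les\ell^{a}X_j .
\]
\end{prop}

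\begin{proof}
Fix $x\in B$ and $u,v\in\La_\ell(x)$, and write $Q=\La_{2\ell}(x)$. Let $S\subset\La$ contain $u$, meet $\partial\La$, and not contain $v$. Consider the two increasing events
\begin{align*}
F_S&:=\{v\lr\partial\La\text{ in }\La\setminus S\},\\
F'_S&:=\{v\text{ is connected in }Q\setminus S\text{ to a neighbor of }S\cap Q\}.
\end{align*}
Both depend only on edges with no endpoint in $S$, so they are jointly independent of $\{\cC_u=S\}$. An open path from $v$ to $u$ in $Q$, stopped just before it enters $S$, realizes $F_S'$. By Lemma~\ref{l:two} and Harris' inequality,
\[
\P\{F_S\}\les\ell^{2d(d-1)}\,\P\{F_S\cap F'_S\}.
\]
On $\{\cC_u=S\}\cap F_S\cap F'_S$, there is a contact in $Q$ between $S$ and the cluster of $v$. Multiplying by $\P\{\cC_u=S\}$ and summing over $S$, we obtain
\[
\P\{u\text{ and }v\text{ are in different boundary clusters}\}\les\ell^{2d(d-1)}\sum_{e\subset Q}\P\{e\text{ is a contact}\}.
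\]
Summing over $u$ and $v$ costs a factor $\ell^{2d}$. Summing over $x$ costs a further factor $\ell^d$, since each edge lies in $\les\ell^d$ of the boxes $Q$. Finally, $2d(d-1)+3d=a$.
\end{proof}

\section{An analysis of the interfaces}
\label{s:int}

In this section and the next, we assume that \eqref{e:H} holds, with $k\ge k_0$ and $k_0$ sufficiently large in terms of $d$. We use the notation of Section~\ref{s:bdry} with
\begin{equation}
\label{e:scales}
n:=k^{24a},\qquad\text{so that}\qquad k^a=n^{1/24}\quad\text{and}\quad k^A=n^{2d}.
\end{equation}
Set $M:=2N$. Let $W(x)$ be the event that at least two clusters of $\La_M(x)$ meet both $\La_{k+1}(x)$ and $\partial\La_M(x)$. Its probability does not depend on $x$, and our aim is the following estimate.

\begin{prop}
\label{p:arms}
$\P\{W(0)\}\le n^{-4/3}$.
\end{prop}

Label each $x\in\La$ with the index of a boundary cluster closest to $x$, breaking ties by a fixed rule. Every vertex of $K_i$ receives the label $i$. Let $I_j$ be the number of edges $e\subset B_j$ whose endpoints have different labels. The next two lemmas place $I_{j+1}$ between the two quantities estimated in Section~\ref{s:bdry}.

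\begin{lem}
\label{l:iso}
For $1\le j\le J-1$ and every configuration,
\[
\sum_i|K_i\cap B_j|^{1/2}\les n^{d/2}+n^{-1/6}I_{j+1}.
\]
\end{lem}

\begin{proof}
Let $V_i$ be the set of vertices of $B_{j+1}$ with label $i$. At most one index satisfies $|V_i|>|B_{j+1}|/2$, and its contribution to the sum is at most $|B_{j+1}|^{1/2}\les n^{d/2}$.

Let $i$ be any other index such that $K_i$ meets $B_j$. The cluster $K_i$ contains a path from $B_j$ to $\partial\La$, so
\[
|V_i|\ge|K_i\cap B_{j+1}|\ge n .
\]
Since $\frac{d-1}d-\frac12\ge\frac16$, it follows that
\[
|K_i\cap B_j|^{1/2}\le|V_i|^{1/2}\le n^{-1/6}|V_i|^{(d-1)/d}.
\]
We now use the isoperimetric inequality in a cube \cite{bl}: if $V$ contains at most half of the vertices of a cube, then at least $c|V|^{(d-1)/d}$ edges of the cube have exactly one endpoint in $V$. For $V=V_i$, all these edges are counted by $I_{j+1}$, and each edge is counted for at most two indices. Summing over $i$ proves the lemma.
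\end{proof}

\begin{lem}
\label{l:inter}
For $1\le j\le J-2$, we have $\E\{I_{j+1}\}\les1+k^aX_{j+2}$.
\end{lem}

\begin{proof}
Let $G$ be the event that $\La_k(x)$ meets a boundary cluster for every $x\in B_J$. For such $x$, a path from $\La_k(x)$ to $\partial\La_{k^A}(x)$ must visit $\partial\La$, because $k^A\ge2N$. By \eqref{e:H} and \eqref{e:scales},
\[
\P\{G^c\}\le|B_J|\,k^{-A}\les n^{-d}.
\]
As $I_{j+1}\les n^d$, the event $G^c$ contributes at most a constant to $\E\{I_{j+1}\}$.

On $G$, the cluster that labels a vertex of $B_J$ is within distance $k$ of it. Thus, if two neighbors $x,y\in B_{j+1}$ have different labels, then $D_{k+1}(x)$ occurs. Therefore
\[
\E\{I_{j+1}\}\les1+\sum_{x\in B_{j+1}}\P\{D_{k+1}(x)\}.
\]
Since $2(k+1)\le n$, Proposition~\ref{p:glue} bounds the last sum by $Ck^aX_{j+2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:arms}]
Proposition~\ref{p:mart} and Lemmas~\ref{l:iso} and \ref{l:inter} give, for $1\le j\le J-2$,
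\[
X_j\les\sqrt{\log n}\,\big(n^{d/2}+n^{-1/6}k^aX_{j+2}\big).
\]
By \eqref{e:scales}, $n^{-1/6}k^a=n^{-1/8}$. If $k_0$ is large enough, then
\[
X_j\le Cn^{d/2}\sqrt{\log n}+n^{-1/12}X_{j+2}.
\]
We apply this for $j=1,3,\dots,J-2$, that is, $6d$ times, and use the trivial bound $X_J\les n^d$. The result is
\[
X_1\les n^{d/2}\sqrt{\log n}.
\]

Now let $x\in\La_{\lfloor n/2\rfloor}$. The box $\La_M(x)$ contains $\La$. On $W(x)$, there are two open paths from $\La_{k+1}(x)$ to $\partial\La_M(x)$ that are not connected in $\La_M(x)$. Stopped at their first visit to $\partial\La$, they lie in different boundary clusters. Hence $W(x)\subset D_{k+1}(x)$. Averaging over $x$ and using Proposition~\ref{p:glue} once more, we get
\[
\P\{W(0)\}\les n^{-d}k^aX_1\les n^{\frac1{24}-\frac d2}\sqrt{\log n}.
\]
For $d\ge3$ we have $\frac d2-\frac1{24}>\frac43$, and the proposition follows for $k_0$ large enough.
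\end{proof}

\section{An analysis of the coarse-grained process}
\label{s:ren}

This section proves Theorem~\ref{t:crit}. Set $R:=M+2$, and note that $R\les n\le k^C$.

An \emph{anchor} of $x$ is a vertex of $\La_k(x)$ that is connected to $\partial\La_{M+1}(x)$. We say that $x$ is \emph{good} if it has an anchor and $W(x)$ does not occur. Suppose that $x$ is good and that $y$ is equal or adjacent to $x$. Any anchor of $y$ lies in $\La_{k+1}(x)$, and is connected to $\partial\La_M(x)$ in $\La_M(x)$. Therefore all anchors of $x$ and $y$ belong to the same cluster of $\La_M(x)$.

Consider a second copy of $\Z^d$, which we call the coarse lattice. To a coarse edge $\{z,z'\}$ we associate the straight segment from $Rz$ to $Rz'$, and we call the edge \emph{good} if every vertex of its segment is good. By the previous paragraph, the following holds.

\begin{enumerate}
\item[($*$)] If a path of good coarse edges joins $z$ to $z'$, then $\La_k(Rz)$ and $\La_k(Rz')$ are joined by an open path that stays within distance $R$ of the corresponding segments. If an infinite self-avoiding path of good coarse edges starts at $z$, then $\La_k(Rz)$ is connected to infinity within distance $R$ of the corresponding segments.
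\end{enumerate}

By \eqref{e:H} and Proposition~\ref{p:arms}, a coarse edge fails to be good with probability at most
\begin{equation}
\label{e:bad}
(R+1)\big(k^{-A}+n^{-4/3}\big)\les n^{-1/3}.
\end{equation}
The state of a coarse edge depends only on the configuration within distance $R-1$ of its segment. Sets of coarse edges at distance at least $2$ from each other are thus independent.

Let $\rho<1$ be the constant of Lemma~\ref{l:planar}. By the theorem of Liggett, Schonmann and Stacey \cite{lss}, there is $\delta=\delta(d)>0$ such that any bond percolation with this range of dependence, and with marginals at least $1-\delta$, dominates Bernoulli percolation with parameter $\rho$. We take $k_0$ so large that the bound in \eqref{e:bad} is at most $\delta/2$. Then the good coarse edges dominate Bernoulli percolation with parameter~$\rho$.

Theorem~\ref{t:crit} is the combination of the three lemmas below.

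\begin{lem}
\label{l:slab}
We have $L(p)\le2R$, $\tau(p)\ge R^{1-d}$ and $p-p_c\ges R^{-d}$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:planar}(i), with probability at least $1/2$ an infinite path of good edges starts from the origin in the coarse plane $\Z^2\times\{0\}^{d-2}$. By ($*$), some $y\in\La_k$ is connected to infinity in $S_R$ with probability at least $(2|\La_k|)^{-1}$. Since $S_R-y\subset S_{2R}$ and $|\La_k|\le R$,
\[
\P\{0\lr\infty\text{ in }S_{2R}\}\ge\frac1{2R},
\]
that is, $L(p)\le 2R$.

Next, the coarse box $\La_h$ is met by $(2h+1)^{d-2}$ disjoint parallel planes, which are independent under Bernoulli percolation. Lemma~\ref{l:planar}(i) and ($*$) give
\begin{equation}
\label{e:disc}
\P\{\La_{hR+k}\nlr\infty\}\le\exp(-h^{d-1})\qquad(h\ge1).
\end{equation}
Letting $h\to\infty$ yields $\tau(p)\ge R^{1-d}$.

Finally, the state of a coarse edge depends on $\les R^d$ edges. If $c$ is small and $p'=p-cR^{-d}$, then under $\P_{p'}$ a coarse edge is still good with probability at least $1-\delta$. Domination and ($*$) show that there is an infinite cluster at parameter $p'$. Hence $p'\ge p_c$.
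\end{proof}

We pass from disjoint crossings to the conductivity as in \cite{gk,cc}.

\begin{lem}
\label{l:sigma}
$\sigma(p)\ges R^{2-2d}$.
\end{lem}

\begin{proof}
Fix $\varphi$ as in \eqref{e:sigma}, and set $u(x):=x_1+\varphi(T_x\omega)$. For an edge $e=\{x,y\}$, write $|\nabla u(e)|=|u(x)-u(y)|$.

Let $h$ be a large integer. In each coarse square $\{0,\dots,h\}^2\times\{w\}$, with $w\in\{0,\dots,h\}^{d-2}$, choose a largest family of edge-disjoint good crossings in the first direction. By Lemma~\ref{l:planar}(iii), the total number $\mathcal N$ of these crossings satisfies $\E\{\mathcal N\}\ge h^{d-1}/4$.

By ($*$), each crossing provides a self-avoiding open path in $Q:=\{-R,\dots,(h+1)R\}^d$ along which $u$ increases by at least $hR-2k-2\|\varphi\|_\infty$. An edge is within distance $R$ of a bounded number of segments, so it lies on a bounded number of these paths. Therefore
\[
\big(hR-2k-2\|\varphi\|_\infty\big)\,\E\{\mathcal N\}\les\E\Big\{\sum_{e\subset Q}\omega_e|\nabla u(e)|\Big\}\les|Q|\,\cE(\varphi)^{1/2},
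\]
where the last step uses stationarity and the Cauchy--Schwarz inequality. Dividing by $h^d$ and letting $h\to\infty$, we get $R\les R^d\,\cE(\varphi)^{1/2}$. It remains to take the infimum over $\varphi$.
\end{proof}

The last lemma is the usual argument for local uniqueness (see \cite[Section~7.4]{grimmett}), in which we keep track of the dependence on $R$.

\begin{lem}
\label{l:uniq}
For every $m\ge1$, we have $\P\{U_m^c\}\les m^{2d}\exp(-m/R^C)$.
\end{lem}

\begin{proof}
For $t\ge1$, consider the shell $\Sigma_t:=\La_{t+21R}\setminus\La_t$. We first show that
\begin{equation}
\label{e:shell}
\P\{x\lr\tilde x\text{ in }\Sigma_t\}\ge R^{-C}\qquad\text{whenever }|x|=|\tilde x|=t+1 .
\end{equation}
Let $h:=\lceil(t+1+10R)/R\rceil$, and let $\Gamma$ be the coarse sphere $\{z:|z|=h\}$. Every vertex within distance $R$ of the segment of an edge of $\Gamma$ lies in $\Sigma_t$.

By symmetry, assume that $x_1=t+1$. Lemma~\ref{l:ham} and a translation give a vertex $x'$ with $x_1'=t+1+10R$ and $x\in\La_{10R}(x')$, such that
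\[
\P\{x\lr x'\text{ in }\La_{10R}(x')\}\ges R^{1-d}.
\]
The box $\La_{10R}(x')$ is contained in $\Sigma_t$, and there is $z\in\Gamma$ with $|Rz-x'|\le R$. By Lemma~\ref{l:two}, $x'$ is connected in $\La_{4R}(x')$ to any given vertex of $\La_k(Rz)$ with probability $\ges R^{-2d(d-1)}$. Construct $\tilde x'$ and $\tilde z$ from $\tilde x$ in the same way.

One can go from $z$ to $\tilde z$ by at most $d+1$ moves, each of which changes one coordinate while another coordinate stays equal to $\pm h$. Since $d\ge3$, each move takes place in a two-dimensional square contained in $\Gamma$. By Lemma~\ref{l:planar}(ii) and Harris' inequality for Bernoulli percolation, $z$ and $\tilde z$ are joined by a good path in $\Gamma$ with probability at least $2^{-d-1}$. By ($*$), there are then deterministic vertices $y\in\La_k(Rz)$ and $\tilde y\in\La_k(R\tilde z)$ with $\P\{y\lr\tilde y\text{ in }\Sigma_t\}\ges k^{-2d}$. Applying Harris' inequality to the chain $x,x',y,\tilde y,\tilde x',\tilde x$ proves \eqref{e:shell}.

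Fix $u,v\in\La_m$, and set $t_j:=m+21Rj$. Let $E_j$ be the event that $u$ and $v$ lie in different clusters of $\La_{t_j}$, both of which meet $\partial\La_{t_j}$. These events decrease with $j$. Condition on a configuration in $\La_{t_j}$ that realizes $E_j$, and choose a vertex of $\partial\La_{t_j}$ in each of the two clusters. By \eqref{e:shell}, these vertices are joined through two outward edges and the shell $\Sigma_{t_j}$ with probability at least $p^2R^{-C}$. Hence
\[
\P\{E_{j+1}\}\le(1-p^2R^{-C})\,\P\{E_j\}.
\]
Taking $j=\lfloor m/(21R)\rfloor$ and summing over $u$ and $v$ gives the required bound on the probability that two clusters cross from $\La_m$ to $\partial\La_{2m}$. By \eqref{e:disc}, the probability that none does is $\les e^{-m/R}$.
\end{proof}

\section{Comparison of the lengths}
\label{s:len}

We write $X\preccurlyeq Y$ if $2+X\le(2+Y)^C$; this relation is transitive, and holds trivially when $Y=\infty$. Let $k_*=k_*(p)$ be the least $k\ge k_0$ for which \eqref{e:H} holds, and fix
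\[
r:=2(A+d+1).
\]
Theorem~\ref{t:crit} gives $L\preccurlyeq k_*$ and $\tau^{-1}\preccurlyeq k_*$. Four more comparisons are needed. The first is the layer argument of \cite{ccn}.

\begin{lem}
\label{l:c1}
$\xi\les L^{d+1}$.
\end{lem}

\begin{proof}
The origin is connected to infinity in the layer $\{|x_d|\le L\}$ with probability at least $1/L$. By Lemma~\ref{l:ham} and Harris' inequality, some vertex at the bottom of this layer has the same property with probability at least $\alpha:=cL^{-d}$. By translation invariance, this holds for every vertex at the bottom of every layer made of $2L+1$ levels.

Set $h_j:=(2L+1)j$. Let $E_j$ be the event that the cluster of the origin in $\{x_d\le h_j\}$ is finite and meets $\{x_d=h_j\}$. These events decrease with $j$. Condition on a configuration in $\{x_d\le h_j\}$ that realizes $E_j$, and choose a vertex $x$ of the cluster with $x_d=h_j$. With probability at least $p\alpha$, the edge $\{x,x+e_d\}$ is open and $x+e_d$ is connected to infinity in the next layer. In that case $E_{j+1}$ fails. Thus $\P\{E_j\}\le(1-p\alpha)^j$, and by symmetry
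\[
\P\{0\lr\partial\La_m,\ |\cC|<\infty\}\le2d\,(1-p\alpha)^{\lfloor m/(2L+1)\rfloor}.
\]
This implies $\xi\le(2L+1)/(p\alpha)$.
\end{proof}

The second is a supermultiplicativity argument, as in \cite{ccgks}.

\begin{lem}
\label{l:c2}
$\chi_r\les(1+\xi)^{dr+2d+1}$.
\end{lem}

\begin{proof}
For $x\in\Z^d$ with $x_1\ge0$, let $g(x)$ be the probability that $\cC$ is finite, contains $x$, and lies in $\{0\le y_1\le x_1\}$. Let $S$ and $S'$ be sets that contribute to $g(x)$ and $g(x')$ respectively. Then $S'':=S\cup(x+e_1+S')$ contributes to $g(x+e_1+x')$, and it determines $S$ and $S'$.

The set $S''$ is connected by open edges as soon as its two parts are and the edge $\{x,x+e_1\}$ is open. Its number of boundary edges is at most the sum of those of $S$ and $S'$. Hence
\[
\P\{\cC=S''\}\ge p\,\P\{\cC=S\}\,\P\{\cC=S'\},
\]
and so $g(x+e_1+x')\ge p\,g(x)g(x')$. Iterating, for every $j\ge1$,
\[
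\big(p\,g(x)\big)^j\le\P\{0\lr\partial\La_{j(x_1+1)-1},\ |\cC|<\infty\}.
\]
Letting $j\to\infty$ gives $g(x)\le p^{-1}e^{-x_1/\xi}$.

If $\cC$ is finite with diameter $w$, then it has two vertices in $\La_w$ that are extremal in some coordinate direction and differ by $w$ in that coordinate. This event therefore has probability at most $d(2w+1)^{2d}p^{-1}e^{-w/\xi}$. On it, $|\cC|\le(w+1)^d$. Summing over $w$ proves the lemma.
\end{proof}

\begin{lem}
\label{l:c3}
$k_*\les1+\chi_r$.
\end{lem}

\begin{proof}
Let $k$ be large and $m:=\lfloor\sqrt k\rfloor$. There are $\ges(k/m)^d$ disjoint boxes $\La_m(x)$ with centers in $\La_k$. By Lemma~\ref{l:ham}, each center is connected to the boundary of its box with probability $\ges m^{1-d}$, and these events are independent. The probability that none of them occurs is at most
\[
\exp(-ck^dm^{1-2d})\le\exp(-c\sqrt k).
\]
If one of them occurs and $\La_k\nlr\infty$, then some vertex of $\La_k$ lies in a finite cluster with at least $m$ vertices. By Markov's inequality and the choice of $r$,
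\[
\P\{\La_k\nlr\infty\}\le e^{-c\sqrt k}+|\La_k|\,\chi_r\,m^{-r}\le e^{-c\sqrt k}+C\chi_r\,k^{-A-1}.
\]
The right side is at most $k^{-A}$ when $k\ge C(1+\chi_r)$, and then \eqref{e:H} holds.
\end{proof}

\begin{lem}
\label{l:c4}
$k_*\les1+\tau^{-1}$.
\end{lem}

\begin{proof}
For $m\ge k$, cover $\partial\La_m$ by at most $C(m/k)^{d-1}$ translates of $\La_k$. If none of them is connected to infinity, then neither is $\La_m$. By Harris' inequality,
\[
\P\{\La_m\nlr\infty\}\ge\P\{\La_k\nlr\infty\}^{C(m/k)^{d-1}}.
\]
Letting $m\to\infty$, we obtain $\P\{\La_k\nlr\infty\}\le\exp(-c\tau k^{d-1})$. Since $d\ge3$, this is at most $e^{-k}\le k^{-A}$ when $k\ge C(1+\tau^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and \ref{t:cond} and of Corollary~\ref{c:crit}]
Theorem~\ref{t:crit} and Lemmas~\ref{l:c1} to \ref{l:c4} give
\[
k_*\preccurlyeq\chi_r\preccurlyeq\xi\preccurlyeq L\preccurlyeq k_*
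\qquad\text{and}\qquad
k_*\preccurlyeq\tau^{-1}\preccurlyeq k_* ,
\]
which proves Theorem~\ref{t:main}. Since $k_*\preccurlyeq\xi$, Theorem~\ref{t:cond} follows from Theorem~\ref{t:crit} with $k=k_*$. Finally, the inequality $p-p_c\ge k^{-C}$ in Theorem~\ref{t:crit} shows that \eqref{e:H} fails at $p_c$ for every $k\ge k_0$, and that $k_*\ge(p-p_c)^{-1/C}$ for $p>p_c$. This proves the corollary.
\end{proof}

\appendix

\section{Planar percolation at high density}

\begin{lem}
\label{l:planar}
There exists $\rho<1$ such that Bernoulli bond percolation on $\Z^2$ with parameter $\rho$ has the following properties for every $h\ge1$.
\begin{enumerate}
\item[(i)] The origin is connected to infinity with probability at least $1/2$, and $\{-h,\dots,h\}^2$ is connected to infinity with probability at least $1-e^{-h}$.
\item[(ii)] Any two vertices of $\{0,\dots,h\}^2$ are connected in this square with probability at least $1/2$.
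\item[(iii)] The largest number of edge-disjoint open left-right crossings of $\{0,\dots,h\}^2$ has expectation at least $h/4$.
\end{enumerate}
\end{lem}

\begin{proof}
These are Peierls estimates. Write $q=1-\rho$.

(i) If the origin is not connected to infinity, it is surrounded by a closed dual circuit. If the square is not connected to infinity, there is such a circuit of length at least $h$. The expected number of closed circuits of length $\ell$ around the origin is at most $\ell(3q)^\ell$, and both claims follow for $q$ small.

(ii) If the two vertices are not connected, they are separated by a closed dual circuit, or by a closed dual path joining two points of the boundary of the square. If it has length $\ell$, then it passes within distance $\ell+1$ of one of the two vertices. The probability is therefore at most $C\sum_{\ell\ge1}\ell^2(3q)^\ell$, which is at most $1/2$ for $q$ small.

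(iii) Suppose that there are fewer than $h/2$ such crossings. By Menger's theorem, there is a dual path from top to bottom, of some length $\ell\ge h$, at least half of whose edges are closed. This has probability at most $h\sum_{\ell\ge h}6^\ell q^{\ell/2}$, which is at most $1/2$ for $q$ small.
\end{proof}

\end{document}
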